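\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\fII{f_{\mathrm{II}}}
\newcommand\ferr{f_{\mathrm{err}}}
\newcommand\Av{\mathcal{A}}
\newcommand\Maj{\mathfrak{M}}
\newcommand\Min{\mathfrak{m}}

\begin{document}

\title[Poisson spacings on tetragonal tori]{The energy levels of a Diophantine tetragonal torus have Poisson spacings}
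\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha>0$ be an algebraic irrational, or any real number with $|\alpha-a/q|\gg q^{-9/4}$ for all fractions $a/q$. We show that the distinct values of $m^2+n^2+\alpha k^2$, rescaled to unit density, are locally distributed as a Poisson process. In particular their gaps are exponentially distributed. These values are the Laplace eigenvalues of a flat three-dimensional torus. We thus obtain the full spacing law predicted by Berry and Tabor, with multiplicities removed, for explicit tori and boxes. The result is unconditional.

The proof uses an iterated Cauchy--Schwarz inequality, valid for arbitrary families of shifts, to reduce correlations of every order to two-point estimates. These are supplied by a Type II sum and by a theorem of Heath-Brown on $\alpha k^2$ modulo one.
\end{abstract}

\maketitle

\section{Introduction}

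The \emph{Berry--Tabor conjecture} \cite{berry-tabor} predicts that the quantum energy levels of a typical integrable system look, at the scale of their mean spacing, like the points of a Poisson process. Its best known consequence is that the gaps between consecutive levels should follow the law $e^{-s}\,ds$. The basic test cases are flat tori, whose levels are the values of a positive definite quadratic form at integer points. See \cite{marklof-survey} for a survey.

Most of what has been proved concerns the pair correlation. Sarnak \cite{sarnak} showed that it is Poissonian for almost all two-dimensional tori, and Eskin, Margulis and Mozes \cite{emm} did so under explicit Diophantine conditions. Marklof \cite{marklof} treated inhomogeneous forms, and Kim, Marklof and Welsh \cite{kmw} have recently treated Diophantine boxes in dimension three. For higher correlations, VanderKam \cite{vanderkam} reached order $d/2$ for almost all tori of dimension $d$, and Aistleitner, Blomer and Radziwi{\l}{\l} \cite{abr} evaluated an averaged triple correlation in dimension two. No bounded number of correlations determines the gaps, however. Sinai \cite{sinai} and Major \cite{major} obtained a full Poisson law in a model where the quadratic form is replaced by a random curve.

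When the form has a rational binary part, its values are taken with unbounded multiplicity and almost all gaps vanish. The question is then posed for the \emph{distinct} levels. For the square torus it was studied by Connors and Keating \cite{connors-keating}, and Freiberg, Kurlberg and Rosenzweig \cite{fkr} derived the Poisson law from a Hardy--Littlewood type conjecture for sums of two squares. We know of no published unconditional proof of the exponential law for a flat torus, with or without multiplicities.

Here we give such a proof for the tori
\[ \R^3/2\pi(\Z\oplus\Z\oplus\alpha^{-1/2}\Z), \]
whose eigenvalues are $m^2+n^2+\alpha k^2$ with $m,n,k\in\Z$. Let $0=E_1<E_2<\dots$ be the distinct eigenvalues, which we call \emph{levels}. If $\alpha$ is irrational, each level is uniquely of the form $s+\alpha k^2$, with $s$ a sum of two squares and $k\geq0$. By Landau's theorem (see \eqref{landau} below), the number of levels up to $E$ is therefore asymptotic to
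\[ W(E):=\frac{2C_0}{3\sqrt\alpha}\,\frac{E^{3/2}}{\sqrt{\log(E+2)}}, \]
where $C_0=0.764\dots$ is the Landau--Ramanujan constant. The rescaled levels $\xi_j:=W(E_j)$ satisfy $\xi_j\sim j$.

\begin{theorem}[Main Theorem]\label{main}
Let $\alpha>0$, and suppose that for some $\kappa>1$ we have
\begin{equation}\label{dioph}
\Big|\alpha-\frac aq\Big|\geq\frac1{\kappa q^{9/4}}\qquad\text{for all fractions }\frac aq.
\end{equation}
Let $U\subset[0,\infty)$ be a finite union of bounded intervals, of measure $\lambda>0$. Then for every integer $r\geq0$,
\[ \lim_{T\to\infty}\frac1T\operatorname{meas}\big\{t\in[0,T]:\#\{j:\xi_j\in t+U\}=r\big\}=e^{-\lambda}\frac{\lambda^r}{r!}. \]
\end{theorem}

\begin{corollary}[Exponential gaps]\label{gaps}
If $\alpha>0$ satisfies \eqref{dioph}, then for every $s>0$,
\[ \lim_{N\to\infty}\frac1N\#\{j\leq N:\xi_{j+1}-\xi_j>s\}=e^{-s}. \]
\end{corollary}

\noindent\textit{Remarks.} Condition \eqref{dioph} holds for almost every $\alpha$ and, by Roth's theorem, for every algebraic irrational. So the results apply, for instance, to $m^2+n^2+\sqrt2k^2$. They also hold for the corresponding box with Dirichlet or Neumann boundary conditions (see \S\ref{gap-sec}). The square base is used in an essential way, and we prove nothing about tori with generic coefficients.

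\medskip
\textsc{The method.} Write an energy $E$ as $x+\gamma$, with $x\in\Z$ and $0\leq\gamma<1$. A level $s+\alpha k^2$ can lie within a few mean spacings of $E$ only if $\{\alpha k^2\}$ is very near $\gamma$, and this selects about $\sqrt{\log E}$ values of $k$. Each of these yields a level if $x-\lfloor\alpha k^2\rfloor$ is a sum of two squares, an event of probability about $1/\sqrt{\log E}$. If the events behave independently, the Poisson law follows by the method of moments, as in Gallagher's work on primes \cite{gallagher} and in \cite{fkr}.

We therefore need an $r$-tuples estimate for sums of two squares, averaged over a thin family of shifts. We have information only about \emph{pairs} of these shifts; their finer statistics are the subject of conjectures of Rudnick, Sarnak and Zaharescu \cite{rsz}. For bounded functions, pairs would suffice. The main step is to transfer this fact to the sums of two squares. We use a sieve majorant and dual functions, as Green and Tao did for the primes \cite{green-tao}, and we replace the unbounded functions one at a time, following the densification idea of Conlon, Fox and Zhao \cite{cfz}. Those papers deal with shifts given by linear forms. Lemma \ref{cs} below allows shifts with no algebraic structure at all.

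\medskip
\textsc{Notation.} We write $\E$ for an average, $e(t):=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, and $\tau(h)$ for the number of positive divisors of $|h|$. For functions on $\Z$ we put $\langle g,g'\rangle:=\sum_x g(x)\overline{g'(x)}$, $\|g\|_2^2:=\langle g,g\rangle$ and $\widehat g(\theta):=\sum_xg(x)e(\theta x)$. The indicator function of the sums of two squares is $b$. It is multiplicative on the positive integers.

\section{Reducing to a correlation estimate}\label{reduce-sec}

We begin by quoting two results. The first is Landau's theorem, in the form given by the Selberg--Delange expansion \cite[Chapter II.5]{tenenbaum}. For each $A'>0$ there is a continuous function $D$ such that, for $t,u\geq2$,
\begin{equation}\label{landau}
\begin{gathered}
B(t):=\sum_{1\leq n\leq t}b(n)=\int_2^tD(u)\,du+O_{A'}(t\log^{-A'}t),\\
D(u)=\frac{C_0}{\sqrt{\log u}}\Big(1+O_{A'}\Big(\frac1{\log u}\Big)\Big).
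\end{gathered}
\end{equation}
The second is \cite[Theorem 2]{heath-brown}.

\begin{theorem}[Heath-Brown]\label{hb}
Suppose that $\alpha$ and $\kappa>1$ satisfy \eqref{dioph}, and put
\[ R_\alpha(K,s):=\frac1K\#\{1\leq k<k'\leq K:\|\alpha(k^2-k'^2)\|\leq s/K\}. \]
Then $R_\alpha(K,s)=s+O(s^{7/8})+O(\kappa^2/\log K)$ for $1\leq s\leq\log K$, with absolute implied constants.
\end{theorem}

Fix $\alpha$, $\kappa$ and $U$ as in Theorem \ref{main}; we may suppose that $U$ has no isolated points. Fix also $0<\eps<1/10$. Implied constants may depend on these data and on the order $r$ of the correlation under discussion. From \eqref{dioph} we have
\begin{equation}\label{dioph2}
\|u\alpha\|,\ \|u/\alpha\|\gg|u|^{-5/4}\qquad\text{for all non-zero }u\in\Z.
\end{equation}
Let $X$ be large, and set
\[ \ell:=\log X,\quad \rho:=C_0\ell^{-1/2},\quad K:=\lfloor\sqrt{X/\alpha}\rfloor,\quad \Delta:=\frac1{\rho K},\quad Y:=\frac\lambda\rho. \]
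Thus $\Delta$ is the mean spacing of the levels near $X$, and $Y\asymp\ell^{1/2}$. Define
\[ J:=\Z\cap[(1+\eps)X,(1+2\eps)X],\qquad I:=\Z\cap[\eps X,2X],\qquad f:=\rho^{-1}b1_I. \]
Note that $\sum_xf(x)\ll X$, and that $x-n\in I$ whenever $x\in J$ and $0\leq n\leq X$.

For $\gamma\in[0,1)$, consider the \emph{window}
\[ S_\gamma:=\{\lfloor\alpha k^2\rfloor:1\leq k\leq K,\ \{\alpha k^2\}\in\gamma+\Delta U\}\subseteq[0,X]. \]
Different $k$ give different elements of $S_\gamma$, since $\Delta=o(1)$. Call $\gamma$ \emph{good} if $\gamma+\Delta U\subset[0,1)$ and $\big||S_\gamma|-Y\big|\leq Y^{31/32}$. From now on $\E_\gamma$ is the average over good $\gamma$.

Choose a good $\gamma$ at random, and then $n,n'\in S_\gamma$ uniformly and independently. Put $\mu_0:=\Prob(n=n')\ll1/Y$. Put $\mu(h):=\Prob(n-n'=h)$ for $h\neq0$, and $\mu(0):=0$. Then $\mu$ is even, and
\[ \psi(\theta):=\E_\gamma|\E_{n\in S_\gamma}e(\theta n)|^2=\mu_0+\widehat\mu(\theta). \]
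The next lemma contains all that we shall use about the windows.

\begin{lemma}[Pairs in a window]\label{windows}
The good $\gamma$ have measure $1-o(1)$. Moreover:
\begin{enumerate}
\item[(i)] $\sum_{a=1}^{q-1}\psi(a/q)\ll\ell^{-1/32}$ for all $q\leq\ell^{1/4}$;
\item[(ii)] $\mu$ is supported on integers $h$ with $|h|\leq X$ and $\|h/\alpha\|\ll\Delta$, and for an absolute constant $C$ we have
\[ \|\mu\|_2^2\ll\ell^C/K,\qquad\sum_{h\neq0}\mu(h)\tau(h)\ll\ell^C; \]
\item[(iii)] $\mu(h)\ll X^{-2/5}$ and $\Prob(n=h)\ll X^{-2/5}$ for all $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\leq\ell^{1/4}$. For $V\subseteq U$, and for $t$ uniform in $[0,q)$, let $Z_V(t)$ count the $1\leq k\leq K$ with $\alpha k^2\in t+\Delta V+q\Z$. If $V$ is a component of $U$, of length $v$, then $Z_V$ has mean $Y_0:=v/(\rho q)$, and
\[ \E Z_V^2=\sum_{k,k'\leq K}\Big(\frac{\Delta v}q-\Big\|\frac{\alpha(k^2-k'^2)}q\Big\|\Big)_+=Y_0+2\int_0^{Y_0}R_{\alpha/q}(K,s)\,ds. \]
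Now $\alpha/q$ satisfies \eqref{dioph} with $\kappa q$ in place of $\kappa$, and $1\leq Y_0\leq\log K$. Theorem \ref{hb}, together with monotonicity in the range $s\leq1$, shows that $Z_V$ has variance $O(Y_0^{15/8})$. Adding up the components, $Z_U$ has mean $Y/q$ and variance $O((Y/q)^{15/8})$. The case $q=1$ and Chebyshev's inequality give the first assertion.

If $\gamma$ is good, exactly $Z_U(\gamma+j)$ elements of $S_\gamma$ are congruent to $j$ modulo $q$. By Parseval's identity,
\[ \sum_{a=1}^{q-1}\Big|\sum_{n\in S_\gamma}e(an/q)\Big|^2\leq q\sum_{j=0}^{q-1}|Z_U(\gamma+j)-Y/q|^2. \]
On dividing by $|S_\gamma|^2$ and averaging we get $O((Y/q)^{-1/8})$, which proves (i).

Suppose that $n-n'=h\neq0$, with $n,n'$ arising from $k,k'$. Then $h^*:=k^2-k'^2$ is non-zero and $|\alpha h^*-h|\ll\Delta$. So $h$ and $h^*$ determine each other, and $\|h/\alpha\|$ and $\|\alpha h^*\|$ are $O(\Delta)$. A given $k$ is chosen with probability $O(\Delta/Y)=O(1/K)$. Hence $\Prob(n=h)\ll1/K$ for all $h$, and $\mu(h)\ll\tau(h^*)/K$. This proves (iii). By the Cauchy--Schwarz inequality, it also reduces (ii) to the bound
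\begin{equation}\label{bohr}
\sum_{\substack{0<h\ll X\\ \|h\theta\|\ll\Delta}}\tau(h)^2\ll K\ell^{O(1)}\qquad(\theta=\alpha,\ 1/\alpha).
\end{equation}

Let $d\leq X^{1/10}$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\leq X/d$ and $|d\theta-a/q|\leq d/(qX)\leq q^{-2}$. By \eqref{dioph2} we have $q\gg X^{4/5}d^{-9/5}\geq1/\Delta$. Any $q$ consecutive integers $h'$ therefore include $O(q\Delta)$ with $\|dh'\theta\|\ll\Delta$. It follows that $O(X\Delta/d)$ of the $h$ in \eqref{bohr} are multiples of $d$. We now get \eqref{bohr} from van der Corput's inequality $\tau(h)^2\ll\sum_{d\mid h,\,d\leq h^{1/20}}\tau(d)^{O(1)}$, for which see \cite{landreau}.
\end{proof}

For $g_1,\dots,g_r:\Z\to\R$, define the symmetric multilinear form
\[ \Lambda(g_1,\dots,g_r):=\E_\gamma\,\E^*_{n_1,\dots,n_r\in S_\gamma}\,\E_{x\in J}\prod_{i=1}^rg_i(x-n_i), \]
where the star means that the $n_i$ are distinct. Sections \ref{dual-sec} to \ref{typeII-sec} are devoted to the following estimate.

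\begin{proposition}[Correlations along windows]\label{corr}
For each $r\geq1$ there is a $c>0$ such that
\[ \Lambda(f-1,g_2,\dots,g_r)\ll\ell^{-c} \]
whenever $|g_i|\leq f+1$ for $i=2,\dots,r$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{main}]
By symmetry and telescoping, the proposition gives $\Lambda(f,\dots,f)=1+o(1)$. Choose $x\in J$ and a good $\gamma$ at random, and put $Z:=\sum_{n\in S_\gamma}b(x-n)$. Since $\rho|S_\gamma|=\lambda+o(1)$ uniformly and $f\geq0$,
\[ \E\,Z(Z-1)\cdots(Z-r+1)=(\lambda^r+o(1))\Lambda(f,\dots,f)=\lambda^r+o(1). \]
So $Z$ converges in distribution, as $X\to\infty$, to the Poisson law of mean $\lambda$.

Now let $E$ be uniform in $[(1+\eps)X,(1+2\eps)X]$. Up to $o(1)$ in total variation we may take $E=x+\gamma$. Then $Z$ counts the levels $s+\alpha k^2\in E+\Delta U$ with $1\leq k\leq K$. We compare it with
\[ Z':=\#\{j:\xi_j\in W(E)+U\}. \]
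In the rest of this proof $X$ is large in terms of $\eps$, and implied constants do not depend on $\eps$.

Only levels in $[X,(1+3\eps)X]$ matter. There are $O(\eps X/\Delta)$ of them, and $W'=(1+O(\eps))/\Delta$ on this interval. For each such level, the conditions $E_j\in E+\Delta U$ and $\xi_j\in W(E)+U$ disagree on a set of $E$ of measure $O(\eps\Delta)$. Next, a level with $k>K$ has $s\leq3\eps X$ and $k\leq(1+O(\eps))K$. So there are $O(\eps^2X/\Delta)$ relevant levels with $k=0$ or $k>K$, and each affects a set of $E$ of measure $O(\Delta)$. Altogether $\Prob(Z\neq Z')\ll\eps$.

The law of $W(E)$ is within $O(\eps)$ of the uniform law on its range. So the conclusion of the theorem holds up to $O(\eps)$ when $t$ is restricted to that range. Apart from an initial segment of length $O_\eps(1)$, the interval $[0,T]$ can be partitioned into such ranges. We let $T\to\infty$ and then $\eps\to0$.
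\end{proof}

\section{Dual functions and a sieve majorant}\label{dual-sec}

The function $f$ lives on a sparse set, so in general it can correlate with a function of small mean square. In this section we show that this cannot happen for functions of the following kind.

\begin{definition}\label{dual-def}
Let $\omega$ range over a probability space, and let $h_1(\omega),\dots,h_r(\omega)$ be integers in $[-X,X]$. Put $h_0:=0$, and suppose that
\begin{equation}\label{spread}
\Prob(h_i-h_j=h)\leq X^{-1/3}\qquad\text{for all }0\leq i<j\leq r\text{ and }h\in\Z.
\end{equation}
A \emph{dual function of order $r$} is a function of the form
\[ G(x)=\E_\omega\,c(\omega)\prod_{j=1}^rg_j(x+h_j(\omega)), \]
where $c$ and $g_1,\dots,g_r$ are complex-valued and bounded by $1$.
\end{definition}

The conjugate of a dual function is a dual function. By taking independent copies of $\omega$, so is the product of two dual functions, and the orders add.

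Given a word $w\in\{0,\dots,r\}^d$ and independent copies $\omega_1,\dots,\omega_d$ of $\omega$, write $h_w:=h_{w_1}(\omega_1)+\dots+h_{w_d}(\omega_d)$.

\begin{lemma}[Cauchy--Schwarz for arbitrary shifts]\label{cs}
Let $r\geq1$ and $d:=2^r$. There is a non-empty set $\mathcal W\subseteq\{0,\dots,r\}^d$ with the following property. If $G$ is as in Definition \ref{dual-def} and $\phi:\Z\to[-1,1]$ is supported on $I$, then
\[ \Big|\frac1X\sum_x\phi(x)G(x)\Big|^{2^{d-1}}\ll\E_{\omega_1,\dots,\omega_d}\Big|\frac1X\sum_x\prod_{w\in\mathcal W}\phi(x+h_w)\Big|. \]
\end{lemma}

\begin{proof}
We may assume that each $g_j$ is supported on $[-3X,3X]$. By a \emph{configuration} we mean a non-empty set of distinct words of the same length, each carrying a function $g_w$ which is bounded by $1$ and supported on $[-3X,3X]$. Its \emph{value} is
\[ \mathcal V:=\E\Big|\frac1X\sum_x\prod_wg_w(x+h_w)\Big|. \]
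We start from the one-letter words $0,1,\dots,r$, carrying $\phi,g_1,\dots,g_r$. The value of this configuration is at least $X^{-1}|\sum_x\phi(x)G(x)|$.

Given a position $i$ and a letter $a$, we make the following \emph{move}. Replace the absolute value by a unimodular factor $u$ depending on the $\omega$'s, and substitute $x-h_a(\omega_i)$ for $x$. The factors with $w_i=a$ no longer depend on $\omega_i$, and only $|x|\ll X$ contribute. The Cauchy--Schwarz inequality in $x$ and in the $\omega$'s other than $\omega_i$ gives
\[ \mathcal V^2\ll\E\,\frac1X\sum_x\Big|\E_{\omega_i}u\prod_{w:\,w_i\neq a}g_w\big(x+h_w-h_a(\omega_i)\big)\Big|^2. \]
Expand the square using two copies $\omega_i,\omega_i'$, and substitute $x+h_a(\omega_i)+h_a(\omega'_i)$ for $x$. We find that $\mathcal V^2\ll\mathcal V'$, where $\mathcal V'$ is the value of a new configuration in which position $i$ has split in two. The words with $w_i=a$ have disappeared. A word with $w_i=v\neq a$ has two descendants, obtained by replacing that letter with $(v,a)$ and with $(a,v)$. They carry $g_w$ and $\overline{g_w}$. The new words are again distinct.

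\emph{Claim.} For any position and any set $\Sigma$ of letters, there is a sequence of $2^{|\Sigma|}-1$ moves, made at that position and at those arising from it, after which a word has descendants if and only if its letter at that position was not in $\Sigma$.

This is trivial if $\Sigma$ is empty. Otherwise pick $a\in\Sigma$ and make the move for $a$. Then apply the claim for $\Sigma\setminus\{a\}$ at the first of the two new positions, and afterwards at the second. Each of the descendants $(v,a)$ and $(a,v)$ survives both procedures exactly when $v\notin\Sigma\setminus\{a\}$. The claim follows by induction.

Apply the claim to the initial configuration with $\Sigma=\{1,\dots,r\}$. The word $0$ has descendants throughout, and after $d-1$ moves no other words remain.
\end{proof}

We next introduce the majorant. Let $\ell^2\leq y\leq\exp(\ell^{2/5})$ and $z:=X^{1/\log y}$. Let $\mathcal Q$ be the set of primes $p\equiv3\pmod4$ in $(y,z]$, and put
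\[ V:=\prod_{p\in\mathcal Q}\Big(1-\frac1p\Big)\asymp\ell^{-1/2}\log y. \]
Let $\nu(n):=1/V$ if $n$ has no prime factor in $\mathcal Q$, and $\nu(n):=0$ otherwise. A sum of two squares divisible by $p\in\mathcal Q$ is divisible by $p^2$. Hence
\begin{equation}\label{majorise}
f\ll(\log y)\,\nu1_I+\ell^{1/2}1_{\mathcal E}\qquad\text{for a set $\mathcal E$ of size }O(X/y).
\end{equation}

Let $t$ be fixed, let $a_1,\dots,a_t=O(X)$ be distinct integers, and let $I'$ be an interval of length $O(X)$. Then
\begin{equation}\label{sieve}
\sum_{x\in I'}\prod_{i=1}^t\nu(x+a_i)=|I'|+O_t(Xy^{-1/2}).
\end{equation}
To see this, let $t_p$ be the number of classes modulo $p$ occupied by the $a_i$. We apply the fundamental lemma of the sieve \cite[Lemma 6.3]{iwaniec-kowalski} at level $X^{1/2}=z^s$, where $s=\frac12\log y$. Its relative error is $O_t(e^{-s})$, so the sum equals
\[ (1+O_t(y^{-1/2}))\,|I'|\prod_{p\in\mathcal Q}\Big(1-\frac{t_p}p\Big)\Big(1-\frac1p\Big)^{-t}+O_t(X^{2/3}). \]
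We have $t_p=t$ for all but $O_t(\ell)$ primes. The product is therefore $1+O_t(\ell/y)$, and \eqref{sieve} follows.

Taking $y=\ell^{t+2}$ in \eqref{majorise} and \eqref{sieve}, we obtain in particular
\begin{equation}\label{upper}
\sum_{x\in I'}\prod_{i=1}^t(f+1)(x+a_i)\ll_tX(\log\ell)^t.
\end{equation}

\begin{proposition}[Dual functions do not concentrate on sums of two squares]\label{dominate}
Let $1\leq\Theta\leq\exp(\ell^{1/3})$. Let $H$ be a linear combination, or an integral, of dual functions of order at most $r$, with coefficients of total absolute value at most $\Theta$. Then
\[ \sum_xf(x)|H(x)|^2\ll\log(\Theta\ell)\sum_{x\in I}|H(x)|^2+X\ell^{-2}. \]
\end{proposition}

\begin{proof}
Let $G$ be a dual function of order at most $2r$, and apply Lemma \ref{cs} with $\phi:=V(\nu-1)1_I$. If two words $w,w'$ differ at position $i$, then on fixing every $\omega$ but $\omega_i$ we see from \eqref{spread} that $\Prob(h_w=h_{w'})\leq X^{-1/3}$. So the $h_w$ are distinct with probability $1-O(X^{-1/3})$.

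When they are distinct, expand $\prod_w\phi(x+h_w)$ and apply \eqref{sieve} to each term, with $I'=\bigcap_w(I-h_w)$. The main terms cancel, leaving $O(Xy^{-1/2})$. Thus, for some $c>0$ depending only on $r$,
\[ \sum_{x\in I}(\nu(x)-1)G(x)\ll X\ell^{1/2}y^{-c}. \]
Now $|H|^2$ is a combination of such $G$ with total weight at most $\Theta^2$, and in particular $|H|^2\leq\Theta^2$. So \eqref{majorise} gives
\[ \sum_xf(x)|H(x)|^2\ll\log y\sum_{x\in I}|H(x)|^2+\Theta^2X\ell\,y^{-c}. \]
Take $y:=(\Theta\ell)^C$, with $C$ large in terms of $r$.
\end{proof}

\section{Reducing to the two-point case}\label{two-sec}

Beyond the sieve, our information about sums of two squares is contained in the next proposition, which is proved in \S\ref{typeII-sec}. It involves no correlation of order greater than two.

\begin{proposition}[Two-point estimates]\label{two-point}
There are non-negative functions $\fII,\ferr$ with $f=\fII+\ferr$, and a function $f^\sharp:\Z\to\R$, such that
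\begin{enumerate}
\item[(i)] $\sum_x\ferr(x)\ll X\ell^{-1/4}$;
\item[(ii)] $\|f^\sharp1_I\|_2^2\ll X\ell^{o(1)}$ and $\E_\gamma\E_{x\in J}|\E_{n\in S_\gamma}f^\sharp(x-n)-1|^2\ll\ell^{-1/40}$;
\item[(iii)] $\|\mu*(\fII-f^\sharp1_I)\|_2^2\ll X\ell^{-1/5}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{corr}]
We treat bounded $g_i$ first, and then remove this restriction.

\emph{The bounded case.} Suppose that $|g_2|,\dots,|g_r|\leq1$. Then $\Lambda(f-1,g_2,\dots,g_r)=|J|^{-1}\langle f-1,\Psi\rangle$, where
\begin{equation}\label{Psi}
\Psi(x):=\E_\gamma\,\E^*_{n_1,\dots,n_r\in S_\gamma}1_J(x+n_1)\prod_{i=2}^rg_i(x+n_1-n_i).
\end{equation}
This function is supported on $I$. The differences that occur in \eqref{spread} are here of the form $\pm n_i$ or $n_i-n_j$. By Lemma \ref{windows} (iii), $\Psi$ is therefore a dual function of order $r$.

Define $\Av g(\gamma,x):=\E_{n\in S_\gamma}g(x-n)$. This is a contraction from $L^2(\Z)$ to the space of functions of $(\gamma,x)$ with squared norm $\E_\gamma\sum_x|\cdot|^2$. Its adjoint is $\Av^*F(x)=\E_\gamma\E_{n\in S_\gamma}F(\gamma,x+n)$. The operator $\mathcal C:=\Av^*\Av$ is given by
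\[ \mathcal Cg=\mu_0g+\mu*g. \]
It has spectrum in $[0,1]$, and it does not increase the supremum norm.

Put $F(\gamma,x):=1_J(x)\prod_{i\geq2}\Av g_i(\gamma,x)$. Then $\Av^*F$ is the expression \eqref{Psi} without the star, and so
\begin{equation}\label{replace}
\Psi=\Av^*F+O(Y^{-1}1_I).
\end{equation}
With $\phi:=\fII-f^\sharp1_I$ we have
\[ \langle f-1,\Psi\rangle=\langle\ferr,\Psi\rangle+\langle f^\sharp-1,\Psi\rangle+\langle\phi,\Psi\rangle. \]
The first term is $O(X\ell^{-1/4})$ by (i). By \eqref{replace} and (ii), the second is
\[ \langle\Av(f^\sharp-1),F\rangle+O(X\ell^{o(1)}/Y)\ll X\ell^{-1/80}. \]

For the third term we approximate $\Psi$ by a convolution with $\mu$. Let $N\asymp\ell^{1/50}$ be an odd integer, and define polynomials $\Phi$ and $\Pi$ by
\[ \Phi(\sin^2t)=\frac{\sin Nt}{N\sin t}=\frac1N\sum_{|j|<N/2}\cos2jt,\qquad\Phi(u)=1-u\Pi(u). \]
On $[0,1]$ we have $u\Phi(u)^2\leq N^{-2}$. We also have $0\leq\Pi(u)\leq N^2$ there, because $1-\cos2jt\leq2j^2\sin^2t$. Finally, $\cos2jt=T_{|j|}(1-2\sin^2t)$, where $T_j$ is the Chebyshev polynomial. The recurrence $T_{j+1}(v)=2vT_j(v)-T_{j-1}(v)$ shows that the absolute values of the coefficients of $\Pi$ sum to at most $7^N$.

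It follows that $\Gamma:=\Pi(\mathcal C)\Av^*F$ satisfies $|\Gamma|\leq7^N$ and $\|\Gamma\|_2\ll N^2X^{1/2}$. Consider
\[ H:=\Psi-\mu*\Gamma=(\Psi-\Av^*F)+\Phi(\mathcal C)\Av^*F+\mu_0\Gamma. \]
The operator $\Phi(\mathcal C)\Av^*$ has norm at most $1/N$, since its product with its adjoint is $\mathcal C\Phi(\mathcal C)^2$. Hence
\[ \|H\|_2\ll X^{1/2}\Big(\frac1Y+\frac1N+\frac{N^2}Y\Big)\ll\frac{X^{1/2}}N. \]
By Lemma \ref{windows} (iii), $7^{-N}\mu*\Gamma$ is a dual function of order $1$. So Proposition \ref{dominate} applies to $H$ with $\Theta=1+7^N$, and it gives $\sum_xf(x)|H(x)|^2\ll X/N$. As $0\leq\fII\leq f$, the Cauchy--Schwarz inequality together with (ii) and (iii) now yields
\begin{gather*}
\langle\fII,H\rangle\ll XN^{-1/2},\qquad\langle f^\sharp1_I,H\rangle\ll X\ell^{o(1)}/N,\\
\langle\phi,\mu*\Gamma\rangle=\langle\mu*\phi,\Gamma\rangle\ll XN^2\ell^{-1/10}.
\end{gather*}
Thus $\langle\phi,\Psi\rangle\ll X\ell^{-1/100}$, and the bounded case holds with $c=1/100$.

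\emph{The general case.} We induct on the number of $g_i$ which are not bounded by $1$. Let $g_i$ be one of them, and write
\[ \Lambda(f-1,g_2,\dots,g_r)=|J|^{-1}\langle g_i,G\rangle. \]
Here $G$ is formed as in \eqref{Psi} from the other $r-1$ functions, including $f-1$. It is supported on $I$, and it is $O(\ell^{r/2})$ times a dual function of order $r$.

The inductive hypothesis, with $\operatorname{sgn}G$ in place of $g_i$, gives $\sum_x|G(x)|\ll X\ell^{-c}$ for some $0<c<1$. Next, expand $G^4$ using four independent samples. The $4(r-1)$ shifts at which our functions are evaluated are distinct with probability $1-O(X^{-1/3})$. So \eqref{upper} gives $\sum_xG(x)^4\ll X(\log\ell)^{4r}$. By H\"older's inequality, $\|G\|_2^2\ll X\ell^{-2c/3+o(1)}$. Proposition \ref{dominate} now shows that
\[ |\langle g_i,G\rangle|^2\ll X\sum_x(f(x)+1)G(x)^2\ll X^2\ell^{-2c/3+o(1)}. \]
This closes the induction, with $c/4$ in place of $c$.
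\end{proof}

\section{The two-point case: Type II sums}\label{typeII-sec}

We prove Proposition \ref{two-point} by the circle method. Put $Q:=\ell^A$, where $A\geq1$ is an absolute constant to be chosen at the end. The major arcs $\Maj\subset\R/\Z$ are the disjoint intervals $|\theta-a/q|\leq Q^5/X$, with $a/q$ reduced and $q\leq Q$. The minor arcs $\Min$ are the complement. Write $v(q):=\tau(q)^5q^{-1}\log Q$, and note that
\begin{equation}\label{v-sums}
\sum_{q\leq Q}qv(q)^2\ll\ell^{o(1)},\qquad\sum_{q\leq Q}qv(q)\ll Q^2.
\end{equation}
The following lemma is of a standard type, and we prove it in Appendix \ref{app}.

\begin{lemma}[Major arcs]\label{major}
There are numbers $\sigma(a/q)\ll v(q)$, indexed by the reduced fractions modulo $1$ with $q\leq Q$, such that $\sigma(0)=1$, $\sigma(-a/q)=\overline{\sigma(a/q)}$ and
\[ \int_{|\beta|\leq Q^5/X}\big|\widehat f(a/q+\beta)-\sigma(a/q)\widehat{1_I}(\beta)\big|^2\,d\beta\ll X\ell^{-2}v(q)^2. \]
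\end{lemma}

We set $f^\sharp(x):=\sum_{a/q}\sigma(a/q)e(-ax/q)$, the sum being over the same fractions.

\medskip
\emph{The decomposition, and part \textup{(i)}.} We extract a small prime factor using Ramar\'e's weights, as in \cite{matomaki-radziwill}. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $(\exp(\ell^{1/4}),\exp(\ell^{3/4})]$, and let $\omega_{\mathcal P}(m)$ be the number of these that divide $m$. Cut this range into $O(\ell^4)$ intervals $(P,P']$ with $P'\leq(1+\ell^{-3})P$. For each interval put
\[ f_P(n):=\frac1\rho\sum_{\substack{n=pm\\ p\in\mathcal P\cap(P,P']}}a_m,\qquad a_m:=\frac{b(m)}{1+\omega_{\mathcal P}(m)}1_{\eps X/P\leq m\leq2X/P'}. \]
Let $\fII$ be the sum of the $f_P$, and let $\ferr:=f-\fII$.

Since $b(pm)=b(m)$ for $p\in\mathcal P$, we have $0\leq\fII\leq f$. Moreover $\fII(n)=f(n)$ unless $n$ is within $O(X\ell^{-3})$ of an end of $I$, or is divisible by the square of a prime in $\mathcal P$, or has no prime factor in $\mathcal P$. The first two cases contribute $O(X\ell^{-2})$ to $\sum\ferr$. For the third we use the bound $\sum_{n\leq x}g(n)\ll\frac x{\log x}\sum_{n\leq x}g(n)/n$, valid for multiplicative $0\leq g\leq1$ \cite[Chapter III.3]{tenenbaum}. It shows that the contribution is
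\[ \ll\frac X{\rho\ell}\prod_{\substack{p\leq2X,\ p\notin\mathcal P\\ p\equiv1\ (\mathrm{mod}\ 4)}}\Big(1+\frac1p\Big)\ll X\ell^{-1/4}. \]

\medskip
\emph{Part \textup{(ii)}.} The frequencies of $f^\sharp$ are $Q^{-2}$-separated. So when we expand a square and sum over an interval, the cross terms contribute $O(Q^6)$. The first bound in (ii) now follows from \eqref{v-sums}. The second reduces to
\[ \sum_{1<q\leq Q}v(q)^2\sum_{a=1}^{q-1}\psi(a/q)\ll\ell^{-1/40}. \]
By Lemma \ref{windows} (i), the $q\leq\ell^{1/4}$ contribute $O(\ell^{-1/32+o(1)})$. For larger $q$ we use
\[ \sum_{a=0}^{q-1}\psi(a/q)=q\mu_0+q\sum_{h:\,q\mid h}\mu(h),\qquad qv(q)^2\ll\ell^{-1/16+o(1)}q^{-1/2}. \]
The terms with $\mu_0$ contribute $O(\ell^{o(1)}/Y)$, by \eqref{v-sums}. For any fixed $0<\eta<1$ we have $\sum_{q\mid h}q^{-1/2}\ll_\eta\tau(h)^\eta$. By H\"older's inequality and Lemma \ref{windows} (ii), the other terms contribute
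\[ \ll\ell^{-1/16+o(1)}\sum_{h\neq0}\mu(h)\tau(h)^\eta\ll\ell^{-1/16+C\eta+o(1)}. \]
This is acceptable when $\eta$ is small.

\medskip
\emph{Part \textup{(iii)}: the major arcs.} We have $\widehat{f^\sharp1_I}(\theta)=\sum_{a/q}\sigma(a/q)\widehat{1_I}(\theta-a/q)$. Restricting each term to its own major arc changes this function by $O(Q^2(X/Q^5)^{1/2})$ in $L^2$. So Lemma \ref{major} and \eqref{v-sums} give
\[ \int_0^1\big|\widehat{f^\sharp1_I}-1_\Maj\widehat f\,\big|^2\ll X/\ell. \]
Also $\widehat{\fII}-1_\Maj\widehat f=1_\Min\widehat{\fII}-1_\Maj\widehat{\ferr}$ and $|\widehat\mu|\leq1$. By Parseval's identity it remains to show that
\begin{equation}\label{two-goals}
\int_\Maj|\widehat{\ferr}|^2\ll X\ell^{-1/5}\qquad\text{and}\qquad\int_\Min\widehat\mu^{\,2}\,|\widehat{\fII}|^2\ll X/\ell.
\end{equation}

For the first bound, put $H(x):=\int_\Maj\widehat{\ferr}(\theta)e(-\theta x)\,d\theta$. The integral to be estimated equals $\|H\|_2^2=\langle\ferr,H\rangle$. Each character is a dual function of order $1$, since $e(-\theta x)=\E_{1\leq h\leq X}\,e(\theta h)e(-\theta(x+h))$. So Proposition \ref{dominate} applies with $\Theta\ll Q^7$. Using (i), we get
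\[ \|H\|_2^4\leq\Big(\sum_x\ferr(x)\Big)\sum_xf(x)|H(x)|^2\ll X\ell^{-1/4}\big(\|H\|_2^2\log\ell+X\ell^{-2}\big), \]
and the first bound follows.

\medskip
\emph{Part \textup{(iii)}: the minor arcs.} The measure $\mu$ is supported on only $X^{1/2+o(1)}$ integers, so a pointwise bound for $\widehat{\fII}$ will not do. We need a bound in mean square along progressions of step $1/\alpha$.

\begin{lemma}[Type II estimate]\label{typeII}
Let $\theta\in\R$ and $\theta_j:=\theta+j/\alpha$. Let $\mathcal J$ be a set of integers of diameter at most $X^{1/2}$, such that $\theta_j\in\Min$ for all $j\in\mathcal J$. Then
\[ \sum_{j\in\mathcal J}|\widehat{\fII}(\theta_j)|^2\ll\ell^9X^2/Q. \]
\end{lemma}

\begin{proof}
By the triangle inequality and duality, it is enough to show that
\[ \Big|\sum_{j\in\mathcal J}c_j\widehat{f_P}(\theta_j)\Big|^2\ll\ell X^2/Q \]
for each $P$, whenever $\sum|c_j|^2=1$. Put $M:=2X/P$ and $\Omega(m):=2\big(\frac{\sin(m/M)}{m/M}\big)^2$. Then $\Omega(m)\geq1$ for $|m|\leq M$, and Poisson summation gives $\sum_m\Omega(m)e(mt)\ll M1_{\|t\|\leq1/M}$. By the Cauchy--Schwarz inequality in $m$, the left-hand side is
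\[ \ll\ell M\sum_m\Omega(m)\Big|\sum_{p,j}c_je(mp\theta_j)\Big|^2\ll\ell M^2\sum_{\substack{p,j,p',j'\\ \|p\theta_j-p'\theta_{j'}\|\leq1/M}}|c_j|^2. \]
Fix $j$, and write $\vartheta:=\theta_j$ and $i:=j'-j$. It suffices to show that there are $O(P^2/Q)$ solutions $(p,p',i)$ to
\begin{equation}\label{count}
\|(p-p')\vartheta-p'i/\alpha\|\leq1/M,
\end{equation}
with $p,p'\in(P,P']$ prime and $|i|\leq X^{1/2}$.

Since $P=X^{o(1)}$, it follows from \eqref{dioph2} that an integer $u$ with $|u|\leq X^{2/3}$ and $\|u/\alpha\|\leq2P/M$ must vanish. In particular $(p,p')$ determines $i$, and $p=p'$ forces $i=0$. So there are $O(P)$ solutions with $p=p'$.

Suppose that there is a solution $(p_0,p_0',i_0)$ with $i_0\neq0$, and let $(p,p',i)$ be any solution with $i\neq0$. Eliminating $\vartheta$ between the two instances of \eqref{count}, and using the remark above, we obtain
\[ (p_0-p_0')p'i=(p-p')p_0'i_0. \]
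As $p\neq p'$, the prime $p'$ divides $p_0'i_0$. This leaves $O(\ell)$ choices for $p'$, and hence $O(P\ell)$ solutions with $i\neq0$.

Finally, suppose that $i=0$ and $u:=p-p'\neq0$. Then $|u\vartheta-a|\leq1/M$ for some integer $a$. Two such pairs $(u,a)$ and $(u',a')$ satisfy $|au'-a'u|\leq2P/M<1$. So all the fractions $a/u$ equal a single reduced fraction $a_0/q$. We then have $q\mid u$ and $|u|\,|\vartheta-a_0/q|\leq1/M$. Since $\vartheta\in\Min$, either $q>Q$ or $|\vartheta-a_0/q|>Q/X$. In both cases there are $O(P/Q)$ values of $u$, and so $O(P^2/Q)$ solutions. As $P\geq\exp(\ell^{1/4})$, this dominates the two earlier counts.
\end{proof}

We now adapt to Bohr sets a device used for correlations averaged over short intervals of shifts (compare \cite{mrt}). By Lemma \ref{windows} (ii), $\mu*\mu$ is supported where $\|h/\alpha\|\ll\Delta$. Take a smooth bump function $\chi(t)=\sum_j\chi_je(-jt)$ on $\R/\Z$ such that $\chi(h/\alpha)=1$ on this support and $\chi_j\ll\Delta(1+\Delta|j|)^{-2}$. Then $\widehat\mu(\theta)^2=\sum_j\chi_j\widehat\mu(\theta-j/\alpha)^2$, and therefore
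\[ \int_\Min\widehat\mu^{\,2}\,|\widehat{\fII}|^2\leq\int_0^1\widehat\mu(\theta)^2\sum_j|\chi_j|\,\big(1_\Min|\widehat{\fII}|^2\big)(\theta+j/\alpha)\,d\theta. \]
Split the sum over $j$ into blocks of length $1/\Delta\leq X^{1/2}$. By Lemma \ref{typeII} and Lemma \ref{windows} (ii), the right-hand side is
\[ \ll\|\mu\|_2^2\,\Delta\,\ell^9X^2/Q\ll X\ell^{C+10}/Q. \]
Taking $A:=C+11$ gives the second bound in \eqref{two-goals}. This proves Proposition \ref{two-point}, and with it Proposition \ref{corr} and Theorem \ref{main}.\qed

\section{Gaps between levels, and boxes}\label{gap-sec}

\begin{proof}[Proof of Corollary \ref{gaps}]
Write $d_j:=\xi_{j+1}-\xi_j$. The set of $t\in[0,\xi_{N+1}]$ for which $[t,t+s]$ contains no $\xi_j$ has measure $\sum_{j\leq N}(d_j-s)_+$. Since $\xi_{N+1}\sim N$, the case $U=[0,s]$, $r=0$ of Theorem \ref{main} gives
\[ \lim_{N\to\infty}\frac1N\sum_{j\leq N}(d_j-s)_+=e^{-s}\qquad(s>0). \]
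For $0<\eta<s$ and any real $d$ we have
\[ \frac{(d-s)_+-(d-s-\eta)_+}\eta\leq1_{d>s}\leq\frac{(d-s+\eta)_+-(d-s)_+}\eta. \]
Average this over $d=d_1,\dots,d_N$, and let $N\to\infty$ and then $\eta\to0$.
\end{proof}

Consider now the box $[0,\pi]^2\times[0,\pi/\sqrt\alpha]$. Its distinct Neumann eigenvalues are exactly the $E_j$. Its Dirichlet eigenvalues are the numbers $m^2+n^2+\alpha k^2$ with $m,n,k\geq1$. A level $s+\alpha k^2$ can fail to be of this form only if $k=0$ or $s$ is a perfect square, and there are $O(E)=o(W(E))$ such levels up to $E$. Deleting them changes the count in Theorem \ref{main} for a set of $t$ of measure $o(T)$. So the theorem, and hence the corollary, holds for both boundary conditions.

We note that the windows which are not good were discarded before any moments were taken. This is why we needed no upper bounds for the higher correlations of $\alpha k^2$ modulo one. For the same reason, Theorem \ref{main} asserts convergence in distribution only, and we make no claim about convergence of the correlation functions of the $\xi_j$.

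\appendix
\section{Sums of two squares on the major arcs}\label{app}

Here we prove Lemma \ref{major}. The inputs are \eqref{landau} and the Siegel--Walfisz theorem. Throughout, $A'$ is an arbitrarily large constant.

Fix a reduced fraction $a/q$ with $q\leq Q$. Let $\mathcal D$ be the set of positive integers whose prime factors all divide $2q$, so that
\begin{equation}\label{D-sums}
\sum_{d\in\mathcal D}d^{-1}\ll\tau(q),\qquad\sum_{d\in\mathcal D}d^{-1/2}\ll\tau(q)^2.
\end{equation}
Write $b$ as the Dirichlet convolution of $b_1:=b1_{\mathcal D}$ and $b_2:=b1_{(\cdot,2q)=1}$. Let $b_1'$ be the Dirichlet inverse of $b_1$. Its Euler factors are $1-p^{-s}$ or $1-p^{-2s}$, so it is bounded by $1$ and supported on the divisors of $4q^2$.

Let $\mathcal R$ be the group of reduced classes $c$ modulo $4q$ with $c\equiv1\pmod4$, and put $\eta(u):=\E_{c\in\mathcal R}e(uc/q)$. By the Chinese remainder theorem, $\eta(ad)$ is a normalised Ramanujan sum times a $2$-adic factor. The latter vanishes if $8$ divides $q/(q,d)$. Hence, with $\varphi$ denoting Euler's function,
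\begin{equation}\label{eta}
|\eta(ad)|\leq\frac2{\varphi(q/(q,d))}\ll\frac{\tau(q)\,(q,d)}q.
\end{equation}

We claim that, for $u\in\Z$ and $X^{1/2}\leq t\leq2X$,
\begin{equation}\label{sw}
\sum_{n\leq t}b_2(n)\big(e(un/q)-\eta(u)\big)\ll t\ell^{-A'}.
\end{equation}
We may discard those $n$ whose largest prime factor is repeated or is at most $\exp(\ell^{1/2})$, since there are $O(t\ell^{-A'})$ of them. The other $n$ with $b_2(n)=1$ are uniquely of the form $mp$, where $p$ is the largest prime factor. Here $b_2(m)=1$, so that $m$ lies in $\mathcal R$ modulo $4q$, and $p\equiv1\pmod4$ ranges over a subinterval of $(\exp(\ell^{1/2}),t/m]$. By the Siegel--Walfisz theorem the sum over $p$ is $O(tm^{-1}\ell^{-A'-1})$. Summing over $m$ gives \eqref{sw}.

Now let $\eps X/2\leq t\leq2X$, and factor each $n\leq t$ as an element $d$ of $\mathcal D$ times an integer coprime to $2q$. By \eqref{D-sums}, the terms with $d>X^{1/4}$ are negligible. To the rest we apply \eqref{sw}, and then we write $b_2$ as the Dirichlet convolution of $b_1'$ and $b$. This gives
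\[ \sum_{1\leq n\leq t}b(n)e(an/q)=\sum_{d\leq X^{1/4}}\sum_{d'}b_1(d)b_1'(d')\eta(ad)B\Big(\frac t{dd'}\Big)+O(X\ell^{-A'}). \]
By \eqref{landau} and partial summation, for $|\beta|\leq Q^5/X$ we obtain
\begin{equation}\label{f-hat}
\widehat f(a/q+\beta)=\int_{\eps X}^{2X}\sigma_t\,e(\beta t)\,dt+O(X\ell^{-A'}),
\end{equation}
where
\[ \sigma_t:=\sum_{d\leq X^{1/4}}\sum_{d'}\frac{b_1(d)b_1'(d')\eta(ad)}{dd'}\cdot\frac{D(t/dd')}\rho. \]
The last factor is $1+O(\log(2dd')/\ell)$. Define
\[ \sigma(a/q):=\sum_{d,d'}\frac{b_1(d)b_1'(d')\eta(ad)}{dd'}. \]
This equals $1$ when $q=1$, and it is conjugated when $a$ changes sign. Both $\sigma(a/q)$ and $\ell(\sigma_t-\sigma(a/q))$ are
\begin{equation}\label{last}
\ll\sum_{d\in\mathcal D}\ \sum_{d'\mid4q^2}\frac{|\eta(ad)|\log(2dd')}{dd'}.
\end{equation}
Put $\delta:=1/\log Q$. Then $\log(2dd')\ll d^\delta\log Q$, and by \eqref{D-sums},
\[ \sum_{d\in\mathcal D}(q,d)\,d^{\delta-1}\leq\sum_{q'\mid q}(q')^\delta\sum_{d\in\mathcal D}d^{-1/2}\ll\tau(q)^3. \]
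Together with \eqref{D-sums} and \eqref{eta}, this shows that \eqref{last} is $O(v(q))$.

Finally, $\widehat{1_I}(\beta)=\int_{\eps X}^{2X}e(\beta t)\,dt+O(Q^5)$ for $|\beta|\leq Q^5/X$. The lemma follows from \eqref{f-hat} on applying Plancherel's theorem to the function $(\sigma_t-\sigma(a/q))1_{[\eps X,2X]}(t)$ and taking $A'$ large.\qed

\end{document}
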